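\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}\,}
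\newcommand{\git}{/\!\!/}

\begin{document}

\title[Smoothings of singular moduli spaces]{On the existence of a smoothing of singular moduli spaces of sheaves on abelian and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bM$ be the moduli space of semistable sheaves with Mukai vector $mw$ on an abelian or K3 surface, where $w$ is primitive and $m\ge 2$. Over $\cc$, apart from O'Grady's two cases, $\bM$ has no symplectic resolution and no deformation improves its singularities. We determine, in every characteristic $p$, which components of the singular locus of $\bM$ can disappear in a flat deformation. In particular, $\bM$ has a smoothing if and only if $m$ is a power of $p$. For a non-ordinary abelian surface the smoothing exists already in equal characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Up to a finite \'etale cover, a compact K\"ahler manifold with vanishing first Chern class is a product of tori, Calabi--Yau manifolds and irreducible symplectic manifolds. The known factors of the last kind are, up to deformation, the two series of Beauville \cite{Bea} and two examples which O'Grady obtained by resolving singular moduli spaces of sheaves \cite{OG1,OG2}. Engel and Marquand \cite{EM} have recently outlined an argument that there are no others with $b_2\ge5$.

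The remaining singular moduli spaces cannot be resolved in this way. This was proved in rank $2$ by Choy and Kiem \cite{CK1,CK2} and by Kaledin and Lehn \cite{KL}, and in general by Kaledin, Lehn and Sorger \cite{KLS}. One might try to deform the singularities away instead. Over $\cc$ this fails as well: the spaces are factorial and terminal \cite{KLS}, so all their deformations are locally trivial by a theorem of Namikawa \cite{Na}. That theorem rests on Hodge theory, whereas the moduli spaces exist in every characteristic.

\begin{question}\label{q}
Which singularities of these moduli spaces can be removed by a deformation over an arbitrary discrete valuation ring? When can all of them be removed?
\end{question}

We answer the second question completely, and the first for the irreducible components of the singular locus.

Let $k$ be an algebraically closed field of characteristic $p\ge0$ and let $S$ be an abelian or K3 surface over $k$. Let $w=(r,c,s)$ be a primitive Mukai vector with $r>0$ and $w^2=c^2-2rs>0$. Let $v=mw$, where $m\ge2$ and $(m,w^2)\ne(2,2)$. The excluded pair gives O'Grady's two cases. Let $\Delta=2mr\,c_2-(mr-1)c_1^2$ be the discriminant of $v$. We fix an ample divisor $H$ satisfying

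\begin{assumption}\label{generic}
No class $\xi\in NS(S)$ with $-(mr)^2\Delta/4\le\xi^2<0$ is orthogonal to $H$.
\end{assumption}

For $1\le a\le m$ let $M_a$ be the moduli space of $H$-semistable sheaves with Mukai vector $aw$, and put $\bM=M_m$. We will see that $\bM$ is a normal projective variety. The irreducible components of its singular locus are the images
$$\Sigma_a=\Sigma_{m-a}\subset \bM\qquad(0<a<m)$$
of the direct sum maps $M_a\times M_{m-a}\to\bM$.

By a \emph{deformation} of $\bM$ we mean a flat scheme $\cX$ of finite type over a complete discrete valuation ring $R$ with residue field $k$, whose special fiber is $\bM$. We assume neither that $\cX$ is a moduli space nor that the symplectic form extends to it. We say that $\Sigma_a$ \emph{persists} in $\cX$ if it lies in the closure of the non-smooth locus of the generic fiber. We call $\cX$ a \emph{smoothing} if the generic fiber is smooth.

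\begin{theorem}\label{main}
\begin{enumerate}
\item For every deformation $\cX$ of $\bM$ there is a divisor $d$ of $m$ such that
$$\Sigma_a\text{ persists in }\cX\iff d\mid a .$$
The number $d$ is a power of $p$ if $p>0$, and $d=1$ if $p=0$.
\item Suppose $p>0$. Every power $d\geq 1$ of $p$ dividing $m$ occurs for a projective deformation over a ring $R$ of characteristic $0$. Its geometric generic fiber can be taken to be a moduli space of sheaves whose Mukai vector is $m/d$ times a primitive vector.
\item If $S$ is a non-ordinary abelian surface, then (2) also holds with $R=k[[t]]$.
\end{enumerate}
\end{theorem}

For a primitive Mukai vector the moduli space is smooth and carries Mukai's nondegenerate $2$-form \cite{Muk}. In characteristic $0$ its deformation type is given by \cite{Yo}. The case $d=m$ therefore yields the following.

\begin{corollary}\label{smoothing}
The variety $\bM$ has a smoothing if and only if $p>0$ and $m$ is a power of $p$. In that case $\bM$ is the reduction of a smooth projective symplectic variety in characteristic $0$. If moreover $S$ is a non-ordinary abelian surface, then $\bM$ has a projective smoothing over $k[[t]]$.
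\end{corollary}

The spaces of \cite{CK2} have Mukai vector $2(1,0,-n)$.

\begin{corollary}
Let $J$ be an abelian surface over $k$ with a generic polarization, and let $n\ge2$. Then $M_J(2,0,2n)$ has a smoothing if and only if $k$ has characteristic $2$. In characteristic $2$ it is the reduction both of one of the singular varieties of \cite{CK2} and of a smooth symplectic variety with a Bogomolov factor of generalized Kummer type of dimension $8n-2$.
\end{corollary}

The mechanism is visible in the equation
$$\textstyle\sum_i[A_i,B_i]=t\cdot\mathrm{Id}$$
for $m\times m$ matrices, which at $t=0$ is the quadratic model of $\bM$ at its most singular points. For $t\ne0$, taking traces shows that there are no solutions unless $p\mid m$, and that for $m=p$ every solution is irreducible.

To prove (1), we attach to an arbitrary deformation a constant $\lambda_a\in k$ which measures how fast $\Sigma_a$ disappears. We show that $\lambda_a$ is additive in $a\in\zz/m$. To prove (2) and (3), we deform $S$ so that $dw$ stays algebraic and becomes primitive. The main difficulty here is that quotients by reductive groups need not commute with reduction modulo $p$. We overcome it with a vanishing theorem, Proposition \ref{vanishing}.

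Section \ref{facts} states the results that we quote. In section \ref{local} we study the local structure of $\bM$. Parts (2) and (3) of Theorem \ref{main} are proved in section \ref{exist}, and part (1) in section \ref{nonexist}.

Moduli spaces of sheaves on these surfaces in characteristic $p$ were studied by Fu and Li \cite{FL} for Mukai vectors coprime to $p$. Fu, Li and Zou \cite{FLZ} treated O'Grady's sixfold for odd $p$. It is classical that a line bundle can become divisible by $p$ under specialization; see \cite{NO}, and \cite{Br} for the related deformation spaces of twisted K3 surfaces. De Cataldo, Maulik, Shen and Zhang \cite{dCMSZ} used characteristic $p$, in a different way, to compare moduli spaces of Higgs bundles of different degrees. The depth argument in Lemma \ref{lift} follows Schlessinger \cite{Sch}. For $p=0$, part (1) of Theorem \ref{main} is due to \cite{KLS,Na}.

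\section{Some properties of moduli spaces, reductive groups and formal Brauer groups}\label{facts}

Bogomolov's inequality holds on $S$ in every characteristic \cite{La2}. Hence Assumption \ref{generic} has its usual consequences \cite[\S4.C]{HL}. The stable factors of a semistable sheaf with Mukai vector $aw$, $a\le m$, have Mukai vectors in $\zz w$, and semistability depends only on the chamber of $H$. After tensoring with a high power of $\cO(H)$, the class $c$ lies in this chamber. \emph{From now on we take $H=c$.}

We have $M_a=Q_a\git G$, where $Q_a$ is the semistable open subset of a Quot scheme and $G=PGL(\nu)$. Suppose that $\cS\to\Spec R$ is a family of abelian or K3 surfaces with special fiber $S$, and that $ac$ lifts to a line bundle on $\cS$. The same construction then gives a projective $R$-scheme $\cM_a=\cQ_a\git G$ \cite{La1}. Its geometric generic fiber is the moduli space for the geometric generic fiber of $\cS$. Assumption \ref{generic} holds on that surface too, because specialization of N\'eron--Severi groups is injective.

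Deformations of a sheaf $F$ have tangent space $\Ext^1(F,F)$. The trace of an obstruction is the obstruction to deforming $\det F$ \cite{Muk,HT}. Since $\mathrm{Pic}^0$ is smooth, obstructions lie in
$$\Ext^2(F,F)_0=\ker(\mathrm{tr})\cong(\mathrm{End}(F)/k)^\vee,$$
both over $k$ and over $R$. Thus $\cQ_a$ is locally defined by $\dim\mathrm{End}(F)-1$ equations in a smooth $R$-scheme. Every component of $Q_a$ has dimension at least
\begin{equation}\label{expected}
\nu^2+a^2w^2+1,
\end{equation}
and $Q_a$ is smooth of this dimension at simple sheaves. The quadratic part of the equations is the Yoneda square
$$\mu:\Ext^1(F,F)\to\Ext^2(F,F)_0 .$$

For a complete intersection $Z=\{\varphi_1=\dots=\varphi_j=0\}$ in a smooth variety $N$, the \emph{obstruction sheaf} is
$$\Ob_Z=\mathrm{coker}(d\varphi:T_N|_Z\to\cO_Z^{\,j}).$$
It is intrinsic and compatible with smooth pull-back. If $Q_a$ has dimension \eqref{expected}, the obstruction theory identifies $\Ob_{Q_a}$ with the traceless relative $\mathcal Ext^2$ of the universal sheaf.

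Next let $\mathbf p(\alpha)=1-\sum\alpha_i^2+\sum_{i\to j}\alpha_i\alpha_j$ for a dimension vector $\alpha$ of a quiver.

\begin{theorem}[{\cite[Theorem 1.2]{CB}}]\label{CB}
Suppose that $\alpha$ is a positive root, and that $\mathbf p(\alpha)>\sum\mathbf p(\beta_t)$ whenever $\alpha$ is a sum of two or more positive roots $\beta_t$. Then, over any algebraically closed field, the zero fiber of the moment map has codimension $\sum\alpha_i^2-1$ in the representation space of the doubled quiver.
\end{theorem}

Group cohomology below is the cohomology of rational representations \cite{Ja}.

\begin{theorem}\label{groups}
\begin{enumerate}
\item \cite{Do} Let $\Gamma=\prod GL(\alpha_i)$. Any tensor product of symmetric powers of direct sums of the modules $\mathrm{Hom}(k^{\alpha_i},k^{\alpha_j})$ has a good filtration. In particular it has no higher $\Gamma$-cohomology.
\item \cite{vdK} Let $PGL(\nu)$ act on a finitely generated commutative algebra $A$ over a noetherian base ring. Then each $H^j(PGL(\nu),A)$ is a finite module over the finitely generated algebra of invariants.
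\end{enumerate}
\end{theorem}

Finally let $p>0$. The universal formal deformation of $S$ lives over $D=W(k)[[t_1,\dots,t_b]]$, where $b=4$ for an abelian surface and $b=20$ for a K3 surface. Its formal Brauer group $\Phi$ is a one-dimensional formal Lie group over $D$ \cite{AM}. We fix a coordinate on $\Phi$. For an Artin local $D$-algebra $B$ with residue field $k$, the connecting map of
$$1\to1+\fm_B\cO_{S_B}\to\cO_{S_B}^\times\to\cO_S^\times\to1$$
sends $\mathrm{Pic}(S)$ to $\Phi(\fm_B)$. In the limit we obtain a homomorphism
$$o:\mathrm{Pic}(S)\to\Phi(\fm_D)=\fm_D .$$
A line bundle $\xi$ lifts to $S_B$ if and only if $o(\xi)$ vanishes in $B$. The map $o$ is zero on $\mathrm{Pic}^0(S)$.

\begin{theorem}[\cite{De,NO}]\label{DNO}
Let $\xi$ be ample. Then $o(\xi)$ is not divisible by $p$ in $D$, and $(S,\xi)$ lifts to a finite extension of $W(k)$. If $S$ is abelian, then $D/(p,o(\xi))$ has pure dimension $3$ and its ordinary locus is dense.
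\end{theorem}

\section{Local structure of $\bM$}\label{local}

In this section we show that the moduli spaces commute with reduction modulo $p$, and we describe $\bM$ near direct sums of distinct stable sheaves. We begin with a dimension count like those in \cite{Yo,KLS}.

\begin{lemma}\label{dim}
For $a\le m$ the scheme $Q_a$ is a normal local complete intersection of dimension \eqref{expected}, in which the stable sheaves are dense. Unless $(a,w^2)=(2,2)$, the strictly semistable sheaves have codimension at least $3$.
\end{lemma}

\begin{proof}
We use induction on $a$ and count dimensions in the stack $[Q_a/GL(\nu)]$, whose expected dimension is $\delta=a^2w^2+1$. A strictly semistable $F$ is an extension
$$0\to F'\to F\to E\to0$$
with $E$ stable. Put $v''=v(E)=bw$, $v'=v(F')=(a-b)w$, $\kappa=\langle v',v''\rangle$ and $h=\hom(F',E)$. By Riemann--Roch and Serre duality, the stack of extensions of a fixed $E$ by a fixed $F'$ has dimension
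$$\mathrm{ext}^1(E,F')-\hom(E,F')=\kappa+h .$$

The extensions with $h=0$ form a stack of dimension at most
$$(v'^2+1)+(v''^2+1)+\kappa=\delta-(\kappa-1).$$
If $h>0$, then $E$ is one of the finitely many stable factors of $F'$, and $h\le a-b\le\kappa/2$. Such pairs $(F',E)$ form a stack of dimension at most $v'^2$. These extensions therefore have dimension at most
$$v'^2+3\kappa/2=\delta-(v''^2+1+\kappa/2)\le\delta-4 .$$

Now $\kappa=b(a-b)w^2\ge2$, and $\kappa\ge4$ unless $(a,w^2)=(2,2)$. This proves the statements on dimension and density. It follows that $Q_a$ is a local complete intersection. For $(a,w^2)\ne(2,2)$ it is normal by Serre's criterion.

If $(a,w^2)=(2,2)$, then $F'$ is stable, so a nonsplit extension with $h=0$ is simple. The split extensions have codimension $3$. Hence $Q_a$ is normal in this case too.
\end{proof}

Let $F=\bigoplus E_i^{\oplus\alpha_i}$ be polystable with Mukai vector $aw$, where the $E_i$ are distinct stable sheaves. Put $\Gamma=\mathrm{Aut}(F)=\prod GL(\alpha_i)$ and $\fh=\mathrm{End}(F)$. Let $C\subset\Ext^1(F,F)$ be the scheme $\mu^{-1}(0)$.

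\begin{lemma}\label{cone}
The cone $C$ is a complete intersection of codimension $\dim\fh-1$, and $H^j(\Gamma,k[C])=0$ for all $j>0$.
\end{lemma}

\begin{proof}
The Serre duality form $\mathrm{tr}(e\circ e')$ on $\Ext^1(E_i,E_i)$ is alternating. This holds also for $p=2$, since the obstruction $e\circ e$ is traceless. Hence, as in \cite{KLS}, $\mu$ is the moment map of a quiver with $v(E_i)^2/2+1$ loops at the vertex $i$ and $\langle v(E_i),v(E_j)\rangle$ edges between $i$ and $j$.

For this quiver $\mathbf p(\beta)=1+(\sum\beta_iv(E_i))^2/2$. The vector $\alpha$ lies in the fundamental region, so it is a root. If $\alpha$ is a sum of $l\ge2$ positive vectors $\beta_t$, then
$$\mathbf p(\alpha)-\sum\mathbf p(\beta_t)\ge\binom l2w^2-(l-1)>0 .$$
So the first claim follows from Theorem \ref{CB}.

Let $P=k[\Ext^1(F,F)]$. The components of $\mu$ give a map $\fh\to P$ which kills the identity element, and a basis of $\fh/k$ maps to a regular sequence. Consider the Koszul complex $K=\Lambda^\bullet\fh\otimes P$, graded so that $\fh$ has degree $2$. Its only homology groups are
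\begin{equation}\label{koszul}
H_0(K)=k[C],\qquad H_1(K)=k[C](-2).
\end{equation}
The second is generated by the identity element, so both identifications are $\Gamma$-equivariant.

For $i\ge1$, the degree $i$ part of the bar complex of the polynomial algebra $\Sym\,\fh$ gives an exact sequence
$$0\to\Lambda^i\fh\to B^0\to B^1\to\dots\to B^{i-1}\to0 .$$
Here $B^0=\fh^{\otimes i}$, $B^{i-1}=\Sym^i\fh$, and each $B^j$ is a direct sum of tensor products of symmetric powers of $\fh$. By Theorem \ref{groups}(1), the modules $P$ and $B^j\otimes P$ have no higher cohomology. Hence $H^j(\Gamma,\Lambda^i\fh\otimes P)=0$ for $j>i\geq 0$, and the hypercohomology $\mathbb H^j(\Gamma,K)$ vanishes for $j>0$.

By \eqref{koszul}, for each $j>0$ and each degree $n$ we obtain an injection
$$H^j(\Gamma,k[C]_n)\hookrightarrow H^{j+2}(\Gamma,k[C]_{n-2}).$$
Repeating this until the degree is negative proves the lemma.
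\end{proof}

\begin{proposition}\label{vanishing}
Let $\Spec A\subset Q_a$ be the preimage of an affine open subset of $M_a$. Then $H^j(G,A)=0$ for all $j>0$.
\end{proposition}

\begin{proof}
Let $\fm$ be a maximal ideal of $A^G$. Let $O$ be the closed orbit over it, with ideal $I\subset A$, and let $F$ be the corresponding polystable sheaf. The stabilizer $\Gamma/\Gm$ is smooth, and the normal space to $O$ in $Q_a$ is $\Ext^1(F,F)$.

By Lemma \ref{cone} the quadratic parts of the equations of $Q_a$ form a regular sequence. So the tangent cone at $q\in O$ is $T_qO\times C$. By homogeneity $Q_a$ is normally flat along $O$, and its normal cone is $G\times^{\Gamma/\Gm}C$. Since $O$ is affine,
$$H^j\Bigl(G,\bigoplus_n I^n/I^{n+1}\Bigr)=H^j(\Gamma/\Gm,k[C])=H^j(\Gamma,k[C])=0 .$$
Thus $H^j(G,A/I^n)=0$, and $H^j(G,I^n)\to H^j(G,A)$ is surjective for every $n$.

Apply Theorem \ref{groups}(2) to the Rees algebra $\bigoplus I^n$. The module $\bigoplus H^j(G,I^n)$ is generated over $\bigoplus(I^n)^G$ in degrees at most some $n_0$. Since $(I^n)^G\subset\fm$ for $n>0$, the image of $H^j(G,I^{n_0+1})$ in $H^j(G,A)$ lies in $\fm H^j(G,A)$. Hence the finite $A^G$-module $H^j(G,A)$ equals $\fm H^j(G,A)$ for every $\fm$, and so it is zero.
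\end{proof}

\begin{proposition}\label{basechange}
Let $\cS\to\Spec R$ be a family on which $ac$ lifts. Then $\cM_a$ is flat over $R$ and its special fiber is $M_a$.
\end{proposition}

\begin{proof}
Let $\pi$ be a uniformizer of $R$. By Lemma \ref{dim} the local equations of $\cQ_a$ form a regular sequence modulo $\pi$. So $\cQ_a$ is flat over $R$.

Let $\Spec\cA\subset\cQ_a$ be the preimage of an affine open subset of $\cM_a$, and put $A=\cA/\pi$. The ring $\cA^G$ has no $\pi$-torsion, so it is flat. Consider the exact sequence
$$0\to\cA^G/\pi\to A^G\to H^1(G,\cA)\xrightarrow{\ \pi\ }H^1(G,\cA)\to H^1(G,A).$$
The last term vanishes by Proposition \ref{vanishing}. Thus $\pi$ is a surjective endomorphism of the finite $\cA^G$-module $H^1(G,\cA)$, and therefore it is injective. Hence $\cA^G/\pi=A^G$.
\end{proof}

\begin{corollary}\label{irreducible}
Each $M_a$ is a normal irreducible projective variety of dimension $a^2w^2+2$. The complement of its stable locus $M_a^s$ has codimension at least $2$, and at least $6$ if $(a,w^2)\ne(2,2)$.
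\end{corollary}

\begin{proof}
In characteristic $0$ the moduli space is nonempty and connected \cite{Yo,KLS}. The same follows in characteristic $p$ by lifting $(S,c)$ and applying Proposition \ref{basechange} and Zariski's connectedness theorem. Normality and the dimension come from Lemma \ref{dim}. The image of $M_b\times M_{a-b}$ has codimension $2b(a-b)w^2-2$.
\end{proof}

Now let $\mathbf a=(a_1,\dots,a_l)$ be positive integers with sum $m$. Let
$$Y_{\mathbf a}\subset M^s_{a_1}\times\dots\times M^s_{a_l}$$
be the open set of tuples of pairwise nonisomorphic sheaves. Its complement in $\prod M_{a_i}$ has codimension at least $2$. By Corollary \ref{irreducible},
\begin{equation}\label{constant}
H^0(Y_{\mathbf a},\cO)=k .
\end{equation}
For $(E_1,\dots,E_l)\in Y_{\mathbf a}$ the sheaf $F=\bigoplus E_i$ has stabilizer $T=\Gm^l/\Gm$ in $G$.

\begin{lemma}\label{slice}
There is an affine $T$-variety $Z\subset Q_m$, with a fixed point $z$ representing $F$, such that:
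\begin{enumerate}
\item $Z\git T\to\bM$ is \'etale, and $[Z/T]$ is the pull-back of $[Q_m/G]$;
\item $Z$ is defined by a regular sequence of invariant functions $\varphi_1,\dots,\varphi_{l-1}$ in a smooth affine $T$-variety $N$ with $T_zN=\Ext^1(F,F)$;
\item $Z^T=N^T$, and this scheme is \'etale over $Y_{\mathbf a}$;
\item $Z\git T$ is Cohen--Macaulay.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit of $F$ is closed and separable, and $T$ is linearly reductive. So (1) is the \'etale slice theorem \cite{BR}. The completion of $Z$ at $z$ is the miniversal deformation space of $F$.

We may shrink $Z\git T$. Choose an equivariant embedding of $Z$ in a smooth $N$ with the same tangent space at $z$. A minimal set of equations spans the dual of
$$\Ext^2(F,F)_0=\Bigl\{(\lambda_i)\in\bigoplus\Ext^2(E_i,E_i)=k^l\ \Big|\ \sum\lambda_i=0\Bigr\},$$
on which $T$ acts trivially. This gives (2).

The $T$-fixed deformations of $F$ are the deformations of its summands. Hence $Z^T$ is \'etale over $Y_{\mathbf a}$. It is then smooth of the same dimension as $N^T$, which gives (3).

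Finally $N\git T$ is Cohen--Macaulay \cite{HR}, and the $\varphi_i$ form a regular sequence on it because taking $T$-invariants is exact. This gives (4).
\end{proof}

We call such a $Z$ a \emph{chart}. Take $\mathbf a=(a,m-a)$ and put $\kappa=a(m-a)w^2$. Then $T=\Gm$, and $N$ has formal coordinates $u_1,\dots,u_n$ of weight $0$, $x_1,\dots,x_\kappa$ of weight $1$ and $y_1,\dots,y_\kappa$ of weight $-1$. In these coordinates
\begin{equation}\label{node}
\widehat\cO_{\bM,F}=k[[u,x,y]]^T/(\varphi),\qquad\varphi=\sum x_iy_i+\text{higher order terms}.
\end{equation}
This ring has dimension $n+2\kappa-2$ and embedding dimension $n+\kappa^2-1$, so it is singular. Hence the singular locus of $\bM$ is the union of the $\Sigma_a$. A sum of two stable sheaves lies on only one of them, so they are its irreducible components.

\section{Existence of a smoothing}\label{exist}

In this section $p>0$, and $d$ is a power of $p$ dividing $m$.

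\begin{lemma}\label{family}
There is a local homomorphism from $D$ to a complete discrete valuation ring $R$ of characteristic $0$, with residue field $k$, such that the image of $o(c)$ in $\Phi(\fm_R)$ has order exactly $d$. If $S$ is a non-ordinary abelian surface, there is also such a homomorphism to $R=k[[t]]$.
\end{lemma}

\begin{proof}
For $d=1$ use Theorem \ref{DNO} in characteristic $0$, and the constant family over $k[[t]]$. So let $d>1$, and put $\xi=(d/p)c$ and $f=o(\xi)$. We need $[p](f)=0$ and $f\ne0$ in $R$.

We use the following fact. Given a nonzero element of a complete noetherian local domain of positive dimension, there is a prime of dimension one which does not contain it. Normalizing the quotient by this prime gives a local homomorphism to a complete discrete valuation ring in which the element stays nonzero.

Write $[p](f)=fg$ with $g\equiv p\pmod f$. Then $g\in\fm_D$. By Theorem \ref{DNO}, $fg=o(p\xi)$ is not divisible by $p$. Let $g_0$ be a prime factor of $g$. It does not divide $p$, and therefore it does not divide $f$. So $pf\ne0$ in the domain $D/(g_0)$. Applying the fact above to $pf$ proves the first claim.

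Now let $S$ be a non-ordinary abelian surface. Modulo $p$ we have $[p](X)=X^pu(X)$. Up to a unit, $u(0)$ is the Hasse invariant, that is, the coefficient of Frobenius on $H^2(\cO)=\Lambda^2H^1(\cO)$. Thus $u(f)$ is not a unit in $D/p=k[[t_1,\dots,t_4]]$.

Let $\mathfrak p$ be a minimal prime over $u(f)$. It has dimension at least $3$. If $f\in\mathfrak p$, then $u(0)\in\mathfrak p$ as well, and the non-ordinary locus of $D/(p,f)$ has dimension at least $3$. This contradicts Theorem \ref{DNO}. So $f\notin\mathfrak p$, and we apply the fact above to $f\in(D/p)/\mathfrak p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Take $R$ as in Lemma \ref{family}. The ample class $dc$ lifts to the induced formal deformation of $S$. So this deformation is the completion of a projective family $\cS\to\Spec R$. By Proposition \ref{basechange}, $\cX=\cM_m$ is a projective deformation of $\bM$.

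On the geometric generic fiber of $\cS$ we have $v=(m/d)w'$, where $w'$ specializes to $dw$. We claim that $w'$ is primitive. Suppose that it is divisible by a prime $\ell$. Since $w$ is primitive, $\ell$ divides $d$, so $\ell=p$. Then $(d/p)c$ lifts to a line bundle over a finite extension of $R$. Hence $(d/p)\,o(c)=0$ in $\Phi(\fm_R)$, contrary to the choice of $R$.

If $d=m$, every semistable sheaf on the generic fiber is stable, and $\cX$ is a smoothing. If $d<m$, apply section \ref{local} to the geometric generic fiber. Its singular locus is the union of the generic fibers of the images of
$$\cM_a\times_R\cM_{m-a}\to\cX,\qquad d\mid a .$$
The sources of these maps are flat and proper over $R$, with special fibers $M_a\times M_{m-a}$. So the closure of the singular locus meets $\bM$ exactly in the union of the $\Sigma_a$ with $d\mid a$.
\end{proof}

\section{Nonexistence of a smoothing}\label{nonexist}

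Now let $p\ge0$ and let $\cX\to\Spec R$ be any deformation of $\bM$. Let $\pi$ be a uniformizer, and put $R_e=R/\pi^e$ and $\cX_e=\cX\otimes R_e$. Let $\fU\subset[Q_m/G]$ be the open substack covered by the charts of Lemma \ref{slice}. It contains $\bM^s$. We first lift the deformation from $\bM$ to $\fU$.

\begin{lemma}\label{lift}
There are flat deformations $\fU_e$ of $\fU$ over $R_e$, compatible as $e$ varies, with the following description over each chart. The stack $\fU_e$ pulls back to $[Z_e/T]$, where $Z_e$ is defined by invariant lifts $\tilde\varphi_i$ of the $\varphi_i$ in a smooth equivariant lift $N_e$ of $N$. The quotient $Z_e\git T$ is the deformation of $Z\git T$ which is \'etale over $\cX_e$.
\end{lemma}

\begin{proof}
Let $U\subset Z\git T$ be the stable locus, and let $Z^s\to U$ be the $T$-torsor over it. The complement of $U$ has codimension at least $6$ in the Cohen--Macaulay affine scheme $Z\git T$. The complement of $Z^s$ has codimension at least $3$ in the complete intersection $Z$. Hence
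$$H^1(U,\cO)=H^2(U,\cO)=0,\qquad H^0(Z^s,\cO)=k[Z],\qquad H^1(Z^s,\cO)=0 .$$

Let $U_e$ be the deformation of $U$ induced by $\cX_e$. By the first two vanishings, the torsor lifts compatibly to torsors $Z^s_e\to U_e$. Put $Z_e=\Spec H^0(Z^s_e,\cO)$. The last two equalities give exact sequences
$$0\to k[Z]\xrightarrow{\ \pi^e\ }\cO(Z_{e+1})\to\cO(Z_e)\to0 .$$
So $Z_e$ is a flat equivariant deformation of $Z$. Its ring of invariants is $H^0(U_e,\cO)$, which is the coordinate ring of the deformation of $Z\git T$. Since $N$ is smooth and $T$ is linearly reductive, the variety $N$, the embedding and the equations all lift equivariantly.

It remains to glue. The overlap of two charts is covered by \'etale base changes of either one, and over it the two deformations agree on the stable locus. A morphism to a quotient of an affine scheme by a torus is given by line bundles and sections of their tensor products. Every line bundle on $[Z/T]$ lifts to $[Z_e/T]$, because $Z$ is affine and $T$ is linearly reductive. Any two lifts to $U_e$ are isomorphic, because $H^1(U,\cO)=0$. Sections and isomorphisms of line bundles extend uniquely from $U_e$ to $[Z_e/T]$, by depth. So the identification of the stable loci extends uniquely in both directions. Uniqueness gives the cocycle condition.
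\end{proof}

By Lemma \ref{slice}(3), the restrictions of the $\tilde\varphi_i$ to the fixed locus $N_e^T$ are divisible by $\pi$. We say that $Y_{\mathbf a}$ \emph{lifts to order $e$} if these restrictions are zero in the charts at all points of $Y_{\mathbf a}$. Equivalently, the fixed schemes $Z_e^T$ are flat over $R_e$. This always holds for $e=1$.

Suppose that $Y_{\mathbf a}$ lifts to order $e$. The differentials $d\varphi_i$ vanish along $Z^T$, so $\Ob_Z|_{Z^T}=\cO^{\,l-1}$. Restricting $(\tilde\varphi_i)$ to $N_{e+1}^T$ and dividing by $\pi^e$ gives a section of this sheaf.

A point of $Z^T$ defines a morphism $BT\to\fU$. The value of our section at that point is the obstruction to extending to $\fU_{e+1}$ any lift of this morphism to $\fU_e$. It is therefore independent of the chart. As an element of $\Ext^2(F,F)_0$, it has $l$ components, namely its traces on the summands $E_i$. These are regular functions on $Y_{\mathbf a}$, and by \eqref{constant} they are constant. We obtain
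\begin{equation}\label{lambda}
\lambda^e(\mathbf a)=(\lambda^e_1(\mathbf a),\dots,\lambda^e_l(\mathbf a))\in k^l,\qquad\sum_i\lambda^e_i(\mathbf a)=0 .
\end{equation}
The variety $Y_{\mathbf a}$ lifts to order $e+1$ if and only if $\lambda^e(\mathbf a)=0$.

We abbreviate $Y_{(a,m-a)}$ to $Y_a$ and $\lambda_1^e(a,m-a)$ to $\lambda^e_a$. Exchanging the two summands in \eqref{lambda} gives
\begin{equation}\label{odd}
\lambda^e_{m-a}=-\lambda^e_a .
\end{equation}

\begin{lemma}\label{persist}
The component $\Sigma_a$ persists in $\cX$ if and only if $Y_a$ lifts to all orders.
\end{lemma}

\begin{proof}
Let $F\in\bM$ come from a point of $Y_a$. Such points are dense in $\Sigma_a$. By Lemma \ref{lift} and \eqref{node},
$$\widehat\cO_{\cX,F}=\Lambda/(\tilde\varphi),\qquad\Lambda=R[[u,x,y]]^T .$$
Let $I\subset\Lambda$ be the ideal generated by the products $x_iy_j$. Let $f$ be the image of $\tilde\varphi$ in $\Lambda/I=R[[u]]$.

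If $Y_a$ lifts to all orders, then $f=0$. The ideal $(u)+I$ then defines a section of $\cX$ through $F$. Its conormal module has rank at least $n+\kappa^2-1>\dim\bM$. So the generic fiber is not smooth along this section, and $\Sigma_a$ persists.

Otherwise some $\lambda_a^e$ is nonzero, and $f$ is $\pi^e$ times a unit. Modulo $\fm_\Lambda I$ we have
$$x_i\,\partial\tilde\varphi/\partial x_j\equiv x_iy_j .$$
So these elements generate $I$. The operators $x_i\,\partial/\partial x_j$ are derivations of $\Lambda$, and the quotient of affine space by $T$ is smooth where some $x_iy_j\ne0$. Hence, in $\Spec\widehat\cO_{\cX,F}$, the non-smooth locus of $\cX$ over $R$ lies in the zero locus of $I+(\tilde\varphi)$. This ideal contains $\pi^e$. Thus $F$ is not in the closure of the non-smooth locus of the generic fiber.
\end{proof}

The constants of different components are linked at the points where three components meet.

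\begin{proposition}\label{additive}
Let $a_1,a_2,a_3$ be positive integers with sum $m$. If $Y_{a_1}$, $Y_{a_2}$ and $Y_{a_3}$ lift to order $e$, then
$$\lambda^e_{a_1}+\lambda^e_{a_2}+\lambda^e_{a_3}=0 .$$
\end{proposition}

\begin{proof}
Put $\mathbf a=(a_1,a_2,a_3)$. We claim that if $j\le e$ and $Y_{\mathbf a}$ lifts to order $j$, then
\begin{equation}\label{claim}
\lambda^j_i(\mathbf a)=\lambda^j_{a_i}\qquad(i=1,2,3).
\end{equation}
The right side vanishes for $j<e$. So the claim shows by induction that $Y_{\mathbf a}$ lifts to order $e$. The proposition then follows from \eqref{claim} for $j=e$ and \eqref{lambda}.

By symmetry it suffices to prove \eqref{claim} for $i=1$. Take a chart $(Z,z)$ at $E_1\oplus E_2\oplus E_3$. Let $T'\subset T$ be the subtorus which scales $E_1$, and put $N'=N^{T'}$ and $Z'=Z^{T'}$. We work near $z$.

The completion of $Z'$ is the product of the miniversal deformation spaces of $E_1$ and of $E_2\oplus E_3$. By Lemma \ref{dim}, $Z'$ is a normal hypersurface in $N'$. Its general point represents the sum of two nonisomorphic stable sheaves with Mukai vectors $a_1w$ and $(m-a_1)w$.

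The restrictions of $\varphi_1,\varphi_2$ to $N'$ thus generate a principal ideal. After an invertible change of these two equations, and the corresponding change of their lifts, we may assume that
$$\varphi_1|_{N'}=0,\qquad Z'=\{\varphi_2=0\}\subset N' .$$
Along $Z'$ the differentials of the equations vanish in the directions normal to $N'$, by $T'$-invariance. Therefore
$$\Ob_Z|_{Z'}=\cO_{Z'}\oplus(\text{a torsion sheaf}),$$
where the first summand corresponds to $\varphi_1$.

Over $Z'$ the universal sheaf splits into two summands. The trace on the summand which deforms $E_1$ is a homomorphism
$$\tau:\Ob_Z|_{Z'}\to\cO_{Z'} .$$
Since $Z'$ is integral, $\tau$ kills torsion. So $\tau$ is the first projection multiplied by a regular function $\gamma$.

Let $Z''\subset N'_{j+1}$ be the hypersurface $\tilde\varphi_2=0$. It is flat over $R_{j+1}$ with special fiber $Z'$. Since $Y_{a_1}$ lifts to order $j$, the function $\tilde\varphi_1$ vanishes on $Z''\otimes R_j$ near the generic point of $Z'$. The scheme $Z''\otimes R_j$ has no embedded points, so $\tilde\varphi_1$ vanishes on all of it. Thus on $N'_{j+1}$ we can write
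\begin{equation}\label{division}
\tilde\varphi_1=\pi^j\psi+\theta\tilde\varphi_2 .
\end{equation}
Reducing modulo $\pi$ gives $\theta\varphi_2=0$ on $N'$. Hence $\theta$ is divisible by $\pi$.

At a general point of $Z'$ the scheme $Z''$ is smooth over $R_{j+1}$. By \eqref{division}, the obstruction to lifting this $T'$-fixed point is $(\psi,0)$. Applying $\tau$ gives $\gamma\psi=\lambda^j_{a_1}$ on a dense open subset of $Z'$, and so also at $z$.

Now restrict \eqref{division} to $N^T_{j+1}$. There $\tilde\varphi_2$ is divisible by $\pi^j$, because $Y_{\mathbf a}$ lifts to order $j$. So $\theta\tilde\varphi_2=0$ and $\tilde\varphi_1=\pi^j\psi$ there. By the definition of $\lambda^j(\mathbf a)$,
$$\lambda_1^j(\mathbf a)=\gamma(z)\psi(z)=\lambda^j_{a_1}.$$
This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\Pi\subset\zz/m$ consist of $0$ and the classes of those $a$ for which $Y_a$ lifts to all orders. By Lemma \ref{persist}, these are the $a$ for which $\Sigma_a$ persists.

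We first show that $\Pi$ is a subgroup. Clearly $\Pi=-\Pi$. Let $a,b\in\Pi$ with $0<a,b<m$ and $a+b\ne m$. Replacing $a,b$ by $m-a,m-b$ if necessary, we may assume that $a+b<m$. If $Y_{a+b}$ lifts to order $e$, then Proposition \ref{additive} and \eqref{odd} give
\begin{equation}\label{sum}
\lambda^e_{a+b}=\lambda^e_a+\lambda^e_b .
\end{equation}
The right side is zero, so $Y_{a+b}$ lifts to order $e+1$. By induction $a+b\in\Pi$. Hence $\Pi=d\zz/m\zz$ for a divisor $d$ of $m$.

Let $\ell$ be a prime factor of $d$, and put $d'=d/\ell$. Since $d'\notin\Pi$, there is a largest $e$ such that $Y_a$ lifts to order $e$ for all multiples $a$ of $d'$ with $0<a<m$. The relation \eqref{sum} applies to these multiples, so
$$\lambda^e_{id'}=i\,\lambda^e_{d'}\qquad(0<id'<m).$$
These constants are not all zero, by the maximality of $e$. Hence $\lambda^e_{d'}\ne0$.

If $d<m$, then $\ell\lambda^e_{d'}=\lambda^e_d=0$, because $d\in\Pi$. If $d=m$, then $\ell\lambda^e_{d'}=\lambda^e_{m-d'}+\lambda^e_{d'}=0$, by \eqref{odd}. In both cases $\ell=0$ in $k$. So every prime factor of $d$ equals $p$.
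\end{proof}

\begin{remark}
The smoothings of section \ref{exist} are moduli spaces of sheaves, so they give no new deformation type of irreducible symplectic manifold. We have not proved that every smoothing of $\bM$ has the same deformation type. Also, for ordinary $S$ the group $\Phi(\fm_R)$ has no $p$-torsion when $R=k[[t]]$, so our construction gives no smoothing in equal characteristic. We do not know whether one exists in that case.
\end{remark}

\end{document}
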